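\documentclass[12pt,a4paper]{amsart}
\usepackage[centering,text={15cm,24cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{conventions}{Conventions}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\shO}{\mathcal{O}}
\newcommand{\shP}{\mathcal{P}}
\newcommand{\shQ}{\mathcal{Q}}
\newcommand{\shX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

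\title[Connecting Calabi--Yau threefolds]{Connecting Calabi--Yau threefolds through toric degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every simply connected Calabi--Yau threefold with a toric degeneration shares a singular limit with Schoen's threefold. The limit is projective and semi-log canonical with trivial dualizing sheaf, so Reid's fantasy holds for this class of threefolds once such limits are admitted. In any dimension, the Hilbert polynomial is the only obstruction to a common limit for two polarized Calabi--Yau or Fano manifolds whose toric degenerations have the same PL type. The approach is to forget the affine structure of the intersection complex and to show that the remaining piecewise integral structure is determined by its lattice point count.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

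\section{Introduction}
A union of toric varieties is commonly regarded as a blueprint for a Calabi--Yau manifold: one chooses a log structure on it and applies a smoothing theorem, such as that of Gross--Siebert \cite{GS11} or Felten--Filip--Ruddat \cite{FFR}. One might expect the singular variety to determine much of the outcome, so that manifolds with very different Hodge numbers need different blueprints. We are going to show that this expectation fails as badly as it can.

The question behind this is how the many families of Calabi--Yau threefolds fit together. Reid \cite{Reid} suggested that all of them might be connected through singular threefolds, see \cite{Gro95} for a projective formulation. The evidence comes largely from working through lists, like the complete intersections in products of projective spaces \cite{GH} or the toric hypersurfaces \cite{KrSk}, see also \cite{AGNT}. No such list is available for the output of the smoothing theorems.

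We call a polarized scheme $(X_0,L_0)$ a \emph{limit} of $(X,L)$ if both are fibers of one polarized flat projective family over an irreducible variety. If $X$ is smooth, this gives a smoothing of $X_0$ to deformations of $X$. A \emph{broken toric variety} is a polarized scheme glued from toric varieties along toric strata (Definition~\ref{def-broken}). Its moment polytopes glue to the \emph{intersection complex} $B$. We say that a Calabi--Yau manifold $X$ has a \emph{toric degeneration} if, for some ample $L$, it has a broken toric limit for which $B$ is a closed PL manifold. Unlike \cite{GS06}, we ask nothing of the total space.

The simplest broken toric varieties are the Stanley--Reisner schemes $\PP(K)$, which have one coordinate subspace for each simplex of a simplicial complex $K$. If $K$ is a sphere, then $\PP(K)$ is semi-log canonical (slc) with trivial dualizing sheaf. Recall that \emph{Schoen's threefold} \cite{Sch} is the general complete intersection of degrees $(1,3,0)$ and $(1,0,3)$ in $\PP^1\times\PP^2\times\PP^2$. Its Hodge numbers are $h^{1,1}=h^{2,1}=19$. We prove the following.

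\begin{theorem}\label{thm-main}
Let $X$ be a simply connected projective Calabi--Yau threefold that has a toric degeneration. There is a triangulation $K$ of $S^3$ such that, for suitable polarizations, $\PP(K)$ is a limit both of $X$ and of Schoen's threefold.
\end{theorem}

Hence any two such threefolds are joined by a chain of projective families in which at most two fibers are singular. No birational modification and no non-K\"ahler manifold is needed. We do not prove Reid's conjecture in its usual form, which allows only canonical singularities and thus asks for connections at finite distance in moduli. Our connections run through large complex structure limits, and we say nothing about threefolds without a toric degeneration, for instance rigid ones.

\begin{example}
A smooth anticanonical hypersurface in a projective toric variety degenerates to the toric boundary, and $B$ is the boundary of the moment polytope. For complete intersections in toric varieties see \cite{Gro05}. The projective smoothings obtained in \cite{GS11} and in \cite[Example~1.8]{FFR} come with a toric degeneration by construction.
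\end{example}

\begin{example}
The quintic threefold polarized by $\shO(54)$ and Schoen's threefold polarized by $\shO(55,72,3)$ both have $L^3=787320$ and $c_2\cdot L=2700$. After passing to a common power of the polarizations, they have a common limit. This limit can be smoothed to Euler number $-200$ as well as to Euler number $0$.
\end{example}

\subsection{Method of Proof}
In the Gross--Siebert program, the topology of the smoothing is encoded in an integral affine structure with singularities on $B$. The scheme $X_0$ only sees the lattices inside the individual cells. Up to subdivision, these form a \emph{ZPL structure}, in the terminology of Kontsevich--Soibelman \cite{KS}. Subdividing $B$ degenerates $X_0$ further, so two broken toric varieties have a common limit as soon as their intersection complexes are isomorphic as ZPL manifolds (\S\ref{sec-broken}). We thus need to construct such isomorphisms.

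The first step is to show that two disjoint copies of a convex polytope in a ZPL manifold can be exchanged by an automorphism, however narrow the passage between them (\S\ref{sec-exchange}). Consequently, a bistellar move in one place cancels against the inverse move anywhere else. Pachner's theorem then shows that a modification which preserves the lattice point count does not change the manifold, provided that a large cube is available as working space (\S\ref{sec-balanced}). A given manifold has no reason to contain such a cube. We get around this by shrinking the manifold one vertex at a time while storing the removed material elsewhere (\S\ref{sec-classification}).

Schoen's threefold enters because of its abelian surface fibration. Adding the fiber class to $L$ changes $L^3$ but not $c_2\cdot L$, and so this one family realizes the Hilbert polynomial of every other, up to scaling (\S\ref{sec-connect}).

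\subsection{Common Limits in Arbitrary Dimension}
Hartshorne \cite{Har} showed that the Hilbert scheme is connected, using paths through highly non-reduced schemes. In the presence of toric degenerations, one reduced scheme suffices.

\begin{theorem}\label{thm-polarized}
Let $(X,L)$ and $(X',L')$ be polarized varieties of dimension $n\ge2$ that have broken toric limits. Assume that the two intersection complexes are PL balls, or that they are PL homeomorphic closed connected orientable manifolds. If $(X,L)$ and $(X',L')$ have the same Hilbert polynomial, then there are a triangulation $K$ of the intersection complex and integers $m,r\ge1$ such that $(\PP(K),\shO(r))$ is a limit of both $(X,L^m)$ and $(X',L'^m)$.
\end{theorem}

The condition on the Hilbert polynomials is clearly necessary.

\begin{example}
Two Fano threefolds of the same anticanonical degree that both degenerate to toric varieties have a common pluri-anticanonical limit. This applies, e.g., to the quadric and $\PP^1\times\PP^2$. For Fano threefolds of small degree, explicit Stanley--Reisner schemes lying on several components of the Hilbert scheme were found by Christophersen--Ilten \cite{CI}.
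\end{example}

If we also allow singular fibers that need not be smoothable, the Hilbert polynomial disappears from the statement.

\begin{theorem}\label{thm-unpolarized}
Let $X$ and $X'$ be projective Calabi--Yau manifolds of dimension $n\ge2$ with toric degenerations whose intersection complexes are PL spheres. Then $X$ and $X'$ are joined by a finite chain of flat projective families over connected curves, all of whose fibers are slc with trivial dualizing sheaf.
\end{theorem}

\subsection{Piecewise Integral Affine Manifolds}
The combinatorial input is the following statement. The terms are defined in \S\ref{sec-zpl}, and $E_M$ denotes the Ehrhart polynomial.

\begin{theorem}\label{thm-zpl}
Let $M,M'$ be compact connected orientable ZPL manifolds of dimension $n\ge2$ with $E_M=E_{M'}$. Assume given an isomorphism of their (possibly empty) boundaries that extends to a PL homeomorphism $M\to M'$. Then it extends to an isomorphism $M\to M'$.
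\end{theorem}

Piecewise unimodular homeomorphisms of surfaces were studied in \cite{Gre,KS}. If arbitrary volume preserving linear maps are allowed, the volume is the only invariant by Henriques--Pak \cite{HP}. The corresponding question for discontinuous maps was raised by Haase--McAllister \cite{HM}, see \cite{LTT} for lattice polytopes. Our isomorphisms may involve rational translations, which amounts to passing to a power of the polarization. Their continuity is what yields a common limit.

\begin{conventions}
Schemes are over $\CC$. A Calabi--Yau manifold is a smooth projective variety with trivial canonical bundle. We use the standard facts on PL collars, balls and regular neighborhoods from \cite{RS}. Throughout, $n\ge2$ and $Q_\rho=[0,\rho]^n$.
\end{conventions}

\section{ZPL Manifolds and Moves}\label{sec-zpl}
A \emph{rational polytope} is a convex polytope with a lattice in its tangent space for which all differences of vertices are rational.

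\begin{definition}
A \emph{ZPL space} is a finite complex of rational polytopes whose lattices agree along faces, taken up to subdivision into rational polytopes. An \emph{isomorphism} is a homeomorphism that, after subdivision, maps each cell to a cell by an affine map identifying the lattices. A \emph{ZPL manifold} is a ZPL space, or an open subset of one, that is a PL manifold.
\end{definition}

Embeddings of open subsets are defined locally. Between subsets of $\RR^n$, they are piecewise of the form $x\mapsto Ax+b$ with $A\in \mathrm{GL}_n(\ZZ)$ and $b\in\QQ^n$. A \emph{chart} is an embedding of an open subset of $\RR^n$. A function is \emph{integral} if it is continuous and piecewise affine with integer slopes and rational constant terms. Since the slopes may be large, integral functions uniformly approximate every continuous function on a compact subset of $\RR^n$.

For $c\in\QQ_{>0}$, we write $cM$ for $M$ with all cells dilated by $c$. If $M$ is compact and $k$ is sufficiently divisible, the cells of $kM$ are lattice polytopes. The number of lattice points of $kM$ is then a polynomial $E_M(k)$, the \emph{Ehrhart polynomial}. It is additive and invariant under isomorphisms. Its $k^n$-coefficient is the volume.

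A subdivision $\shQ$ of a complex $\shP$ is \emph{regular over $\shP$} if there is a continuous function that is convex on each cell of $\shP$ and whose domains of linearity in that cell are cells of $\shQ$. This relation is transitive. We use two classical results.

\begin{theorem}[{\cite[Chapters II and III]{KKMS}}]\label{thm-kkms}
For every finite complex $\shP$ of rational polytopes there is $k\ge1$ such that $k\shP$ has a regular triangulation into unimodular simplices. Every finite complex of rational cones has a subdivision into unimodular cones.
\end{theorem}

Let $A,B$ be disjoint simplices with $p$ and $q$ vertices, where $p,q\ge1$ and $p+q=n+2$. The \emph{bistellar move} $\pi_p$ replaces the $n$-ball $Y_p=\partial A*B$ by the $n$-ball $Y_q=A*\partial B$, which has the same boundary. Its inverse is $\pi_q$.

\begin{theorem}[\cite{Pac,Cas}, see also \cite{Lic}]\label{thm-pachner}
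Let two triangulated compact PL manifolds have the same triangulated boundary. If they are PL homeomorphic relative to the boundary, then they are related by bistellar moves that leave the boundary unchanged.
\end{theorem}

\begin{definition}
A \emph{move} is a pair $(N,N')$ of compact ZPL $n$-manifolds, not necessarily connected, with an identification $\partial N=\partial N'$ of ZPL spaces that extends to a PL homeomorphism. Its \emph{increment} is $E_{N'}-E_N$, and it is \emph{balanced} if the increment is zero. To \emph{perform} the move on a copy of $N$ in the interior of $M$ means to cut out $N$ and glue in $N'$.
\end{definition}

We view $\pi_p$ as a move by making all simplices unimodular, and we denote its increment by $\delta_p$. Let $V$ be the $\QQ$-span of the monomials $k^j$ with $1\le j\le n$ and $j\equiv n \bmod 2$.

\begin{lemma}\label{lem-bistellar}
\begin{enumerate}
\item $Y_p$ is isomorphic to a convex rational polytope in $\RR^n$.
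\item The move $\pi_p$ has an orientation reversing symmetry.
\item The cones over $Y_p$ and $Y_q$ are subdivisions of the same rational cone. If $p=q$, then $Y_p$ and $Y_q$ are subdivisions of the same polytope.
\item The $\delta_p=-\delta_q$ with $p<q$ are linearly independent elements of $V$, and every monomial of $V$ occurs in $\delta_1$.
\item The increment of every move lies in $V$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), $Y_1$ is a simplex. If $p\ge2$, pick a vertex $b$ of $B$, take a simplex on the other $n+1$ vertices and place $b$ at the barycenter of $A$. In the affine lattice generated by all $n+2$ points, $\partial A*B$ is a unimodular triangulation of this simplex. For (2), transpose two vertices of $A$ or two vertices of $B$.

For (3), take the lattice generated by the vertices of $A$ and $B$ with the one relation $\sum_{a\in A}a=\sum_{b\in B}b$. The two triangulations of this circuit are $Y_p$ and $Y_q$, and both are unimodular. If $p=q$, the generators lie in an affine hyperplane.

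For (4), $E_{Y_p}(k)$ counts the monomials of degree $k$ in the $n+2$ vertices that are not divisible by the product of the vertices of $A$. Hence
$$\delta_p(k)=\binom{k-p+n+1}{n+1}-\binom{k-q+n+1}{n+1}.$$
The binomials for $p=1,\dots,n+1$ are linearly independent. One checks that $\delta_p(0)=0$ and $\delta_p(-k)=(-1)^n\delta_p(k)$, so $\delta_p\in V$. Furthermore, $(n+1)!\,\delta_1$ is the difference of $k(k+1)\cdots(k+n)$ and $k(k-1)\cdots(k-n)$, so its coefficients on $V$ are positive.

For (5), apply Theorem~\ref{thm-kkms} to $N\cup_\partial N'$ and then Theorem~\ref{thm-pachner}. This writes the move as a sequence of rescaled bistellar moves.
\end{proof}

\begin{example}\label{ex-cylinder}
Inserting a cylinder $\partial Q_\rho\times[0,\ell]$ between the cube $Q_\rho$ and its exterior is a move with increment $\ell F_\rho$, where
$$F_\rho(k)=k\big((\rho k+1)^n-(\rho k-1)^n\big).$$
For $\dim V$ distinct values $\rho>0$, the $F_\rho$ form a basis of $V$, because a generalized Vandermonde determinant with distinct positive nodes is non-zero.
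\end{example}

\begin{lemma}\label{lem-realize}
Given $\rho$, there is $\eta>0$ such that every $P\in V$ whose $k^n$-coefficient exceeds $-\eta$ is the increment of a move $(Q_\rho,D)$.
\end{lemma}
\begin{proof}
Let $c_n$ be the $k^n$-coefficient. If $c_n>0$, we first insert a cylinder of volume $c_n$ and continue inside the cube. So assume $|c_n|<\eta$. For $\eps>0$, there is a unique expression
$$P(k)=\sum_{i=1}^{\dim V}m_i\,\delta_1(i\eps k),$$
by Lemma~\ref{lem-bistellar}(4) and the same determinant. Each $m_i$ is a fixed rational linear combination of the numbers $c_j\eps^{-j}$, where the $c_j$ are the coefficients of $P$. Thus the $m_i$ are integers if $1/\eps$ is a sufficiently divisible integer, and
$$\eps^n\sum|m_i|\le C|c_n|+O(\eps)$$
with $C$ depending only on $n$. For small $\eta$ and $\eps$, we can therefore place disjointly in $Q_\rho$, for each $i$, a number $|m_i|$ of copies of $i\eps Y_1$ if $m_i>0$, or of $i\eps Y_{n+1}$ if $m_i<0$. Perform the bistellar moves on all of them.
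\end{proof}

\section{Cones and Collars}
The next lemma is the familiar interpretation of bistellar moves as toric flips.

\begin{lemma}\label{lem-cones}
Let $C_1,C_2$ be complexes of rational cones whose links are PL balls of the same dimension. Every homogeneous isomorphism $\partial C_1\to\partial C_2$ extends to a homogeneous isomorphism $C_1\to C_2$.
\end{lemma}
\begin{proof}
Subdivide $C_1\cup_\partial C_2$ into unimodular cones. A PL homeomorphism between the boundaries of two balls extends to the balls, so the two triangulated links are related by bistellar moves relative to the boundary. As in Lemma~\ref{lem-bistellar}(3), which holds in every dimension, each of these moves only changes the subdivision of the cone.
\end{proof}

\begin{proposition}\label{prop-collar}
Let $H$ be a union of boundary components of each of two compact ZPL $n$-manifolds $N_1,N_2$. The identity of $H$ extends to an isomorphism between neighborhoods of $H$ in $N_1$ and $N_2$. In particular, $H$ has a collar $H\times[0,\eps]$ in $N_1$.
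\end{proposition}
\begin{proof}
Choose triangulations of $N_1,N_2$ that agree on $H$. For a simplex $\tau\subset H$, let $T_\tau$ be its tangent space and let $C_i(\tau)$ be the tangent cone of $N_i$ at an interior point of $\tau$. The quotient $\bar C_i(\tau)=C_i(\tau)/T_\tau$ is a complex of cones whose link is a PL ball. Lifting the primitive generators of a unimodular subdivision gives a splitting $C_i(\tau)\cong T_\tau\times\bar C_i(\tau)$.

We construct homogeneous $T_\tau$-equivariant isomorphisms $\Phi_\tau:C_1(\tau)\to C_2(\tau)$ that are the identity on the boundary. We require that, for $\tau\subsetneq\tau'\subset H$ and for $x$ in the relative interior of the tangent cone of $\tau'$ along $\tau$,
\begin{equation}\label{eq-compatible}
\Phi_\tau(x+v)=x+\Phi_{\tau'}(v)\qquad\text{for all small }v\in C_1(\tau').
\end{equation}
The construction is by descending induction on $\dim\tau$. If $\dim\tau=n-1$, both cones are half-spaces, and we take a linear isomorphism.

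In general, \eqref{eq-compatible} prescribes $\Phi_\tau$ near every point of $\partial C_1(\tau)\setminus T_\tau$. The prescriptions are consistent because the $\Phi_{\tau'}$ satisfy \eqref{eq-compatible} among themselves. They are homogeneous and equivariant, so they have the form
$$(u,x)\mapsto(u+f(x),g(x)),$$
for $x$ in the cone over a neighborhood of the boundary of the link. Shrink this neighborhood to a rational PL collar. Its image under $g$ is again a collar, and the closures of the complements of the two collars are PL balls. By Lemma~\ref{lem-cones}, $g$ extends to an isomorphism $\bar C_1(\tau)\to\bar C_2(\tau)$. To extend $f$, take a unimodular subdivision of $\bar C_1(\tau)$ in which the cone over the collar is a subcomplex with $f$ linear on its cones. Set $f=0$ on all other primitive generators. This completes the induction.

Near an interior point $x$ of $\tau$, now define a map by $x+v\mapsto x+\Phi_\tau(v)$. By \eqref{eq-compatible}, these germs glue to a local isomorphism defined near $H$. It is the identity on $H$, so it is injective on a smaller neighborhood. For the last statement take $N_2=H\times[0,1]$.
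\end{proof}

\begin{corollary}\label{cor-extend}
Let $Y\subset\RR^n$ be a convex rational $n$-polytope. Every embedding of $Y$ into the interior of a compact ZPL $n$-manifold $M$ extends to a neighborhood of $Y$.
\end{corollary}
\begin{proof}
Apply Proposition~\ref{prop-collar} to the closures of the complements of $Y$ in $M$ and in a large cube.
\end{proof}

\section{Exchanging Polytopes}\label{sec-exchange}
In this section, $M$ is a connected oriented ZPL $n$-manifold without boundary, possibly non-compact. Charts preserve the orientation and automorphisms have compact support.

\begin{lemma}\label{lem-germs}
Let $e_1,e_2$ be charts of $M$ defined near a rational point $p\in\RR^n$. There is an automorphism $\varphi$ of $M$ with $\varphi e_1=e_2$ near $p$.
\end{lemma}
\begin{proof}
Write points of $\RR^n$ as $(x_1,x_2,z)$ and set $h=\max(|x_1|,|x_2|)$. Let $\alpha(h,z)$ be an integral function with compact support in $\{h>0\}$. Move each point counterclockwise along the square on which $h$ and $z$ are constant, by the arc length $\alpha(h,z)$. Along each side of the squares, $h$, $z$ and the arc length are lattice coordinates, so this is an automorphism of $\RR^n$.

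Consider the point $(c,0,0)$ for a small rational $c>0$. If $\alpha$ equals a constant smaller than $c$ in absolute value near $(c,0)$, the germ of the automorphism at this point is a translation in direction $x_2$. If $\alpha=\pm(h-c)$ near $(c,0)$, the germ is an elementary shear. In both cases the support can be kept within distance $O(c)$ of the point.

We may permute coordinates, subdivide translations into small steps, and use that elementary shears generate $\mathrm{SL}_n(\ZZ)$. It follows that, in a connected open subset of $\RR^n$, every germ of an element of $\mathrm{SL}_n(\ZZ)\ltimes\QQ^n$ that takes one rational point of the set to another extends to an automorphism of the set.

The complement of the $(n-2)$-skeleton in $M$ is connected and covered by charts. Hence there is a finite sequence of charts with connected domains, beginning with $e_1$ and ending with $e_2$, in which consecutive images overlap. Each transition map is affine near some rational point. We move the germ of $e_1$ at $p$ through these points, one chart at a time, and finally to the germ of $e_2$ at $p$.
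\end{proof}

\begin{theorem}\label{thm-exchange}
Let $Y\subset\RR^n$ be a convex rational polytope, and let $e_1,e_2:U\to M$ be charts with disjoint images, defined on a neighborhood $U$ of $Y$. There is an automorphism $\varphi$ of $M$ with $\varphi e_1=e_2$ and $\varphi e_2=e_1$ near $Y$.
\end{theorem}
\begin{proof}
We prove the statement for $Y\subset\RR^d\times\{0\}$ and all $M$, by induction on $d\le n$. If $d=0$, take a third chart $e_3$ at the point $Y$. By Lemma~\ref{lem-germs}, we can move $e_1$ to $e_3$, then $e_2$ to $e_1$, then $e_3$ to $e_2$. Each time we work in the complement of the one center that is not involved, which is connected since $n\ge2$.

Let $d\ge1$. Write points of $\RR^n$ as $(y,t)$ with $t$ the $d$th coordinate, and let $Y'$ be the projection of $Y$ to the $y$-space. Approximating the lower and upper boundary of $Y$, we find integral functions $a<b$ of $y$, a convex open polyhedral neighborhood $W$ of $Y'$, and $\eta>0$, such that $a(y)<t<b(y)$ on $Y$ and
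$$\{(y,t)\mid y\in\overline W,\ a(y)-\eta\le t\le b(y)+\eta\}\subset U.$$
The set $Z=\{y\in\overline W,\ a\le t\le b+\eta\}$ is a PL ball, so $G=M\setminus(e_1(Z)\cup e_2(Z))$ is connected. On $U'=W\times(-\eta,\eta)$ we have the charts $e_i'(y,s)=e_i(y,a(y)+s)$. Set
$$M^*=G\cup e_1'(U')\cup e_2'(U').$$
This is a connected open subset of $M$, in which the two copies of $U'$ are attached to $G$ along their lower halves $\{s<0\}$. By induction, $M^*$ has an automorphism $\psi$ that exchanges $e_1'$ and $e_2'$ on a neighborhood $W'\times(-\eta',\eta')$ of $Y'\times\{0\}$.

Only now do we choose an integral function $f$ with compact support in $W'$, such that $0\le f\le b-a$ and $f=b-a$ near $Y'$. The \emph{lens}
$$\Lambda=\{(y,t)\mid y\in\supp f,\ a(y)\le t\le a(y)+f(y)\}$$
contains a neighborhood of $Y$. Let $M_f$ be obtained from $M$ by collapsing the $t$-segments of $e_1(\Lambda)$ and $e_2(\Lambda)$ to points. It is a ZPL manifold with two charts $U'\to M_f$, given by
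$$(y,s)\longmapsto\begin{cases}e_i(y,a(y)+s)& s\le0,\\ e_i(y,a(y)+f(y)+s)& s\ge0.\end{cases}$$
In these charts, each lens has become the \emph{slit} $\supp f\times\{0\}$. The images of the upper halves lie in $e_i(Z)$, so the two charts again meet $G$ exactly in their lower halves. Thus $M^*$ is also an open subset of $M_f$, and $\psi$ extends by the identity to an automorphism of $M_f$.

This automorphism exchanges the two slits and is the identity in the coordinates $(y,s)$ near them. The complement of the slits in $M_f$ is the complement of the lenses in $M$. We therefore obtain an automorphism of the latter which equals $e_2e_1^{-1}$ near $e_1(\Lambda)$ and $e_1e_2^{-1}$ near $e_2(\Lambda)$. Extending it over the lenses by these formulas gives $\varphi$.
\end{proof}

\section{Balanced Moves}\label{sec-balanced}
From now on, $M$ is a compact connected orientable ZPL $n$-manifold, and isomorphisms are the identity on the boundary.

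\begin{lemma}\label{lem-cancel}
Suppose the interior of $M$ contains disjoint copies of $Y_p$ and $Y_q$, where $p+q=n+2$. Performing $\pi_p$ on the first and $\pi_q$ on the second yields a manifold isomorphic to $M$.
\end{lemma}
\begin{proof}
Let $\tilde M$ be the result of performing only $\pi_q$. It contains two disjoint copies of $Y_p$. The two manifolds to be compared arise from $\tilde M$ by performing $\pi_p$ on one copy or on the other. By Lemma~\ref{lem-bistellar}(1),(2) and Corollary~\ref{cor-extend}, both copies are given by orientation preserving charts on a neighborhood of a convex polytope. Theorem~\ref{thm-exchange} provides an automorphism of $\tilde M$ that exchanges them.
\end{proof}

\begin{proposition}\label{prop-balanced}
For every balanced move $(N,N')$ there is $c>0$ with the following property. If the interior of $M$ contains disjoint copies of $N$ and $Q_c$, then performing the move yields a manifold isomorphic to $M$.
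\end{proposition}
\begin{proof}
After rescaling, the move is a sequence of bistellar moves, by Theorems~\ref{thm-kkms} and~\ref{thm-pachner}. Those with $p=q$ do not change the ZPL structure by Lemma~\ref{lem-bistellar}(3). Let $\pi_{p_1},\dots,\pi_{p_r}$ be the others, and set $q_j=n+2-p_j$. Choose $c$ so large that $Q_c$ contains disjoint copies of $Y_{q_1},\dots,Y_{q_r}$.

Let $M'$ be the result of the move $(N,N')$, and let $M''$ arise from $M'$ by performing $\pi_{q_j}$ on the $j$th of these copies for every $j$. Carrying out $\pi_{p_j}$ and $\pi_{q_j}$ simultaneously, for one $j$ after the other, we get $M\cong M''$ from Lemma~\ref{lem-cancel}.

The move is balanced, so $\sum_j\delta_{q_j}=0$. By Lemma~\ref{lem-bistellar}(4), each value $q$ occurs among the $q_j$ as often as $n+2-q$ does. The moves leading from $M'$ to $M''$ thus come in mutually inverse pairs, and Lemma~\ref{lem-cancel} gives $M'\cong M''$.
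\end{proof}

Note that the constant $c/k$ works for the rescaled move $(\frac1kN,\frac1kN')$.

\section{The Classification}\label{sec-classification}
\begin{proof}[Proof of Theorem~\ref{thm-zpl}]
\emph{Step 1: setting aside a cube.}
By Proposition~\ref{prop-collar}, $M$ and $M'$ contain a common collar $\partial M\times[0,\eps]$. Choose in each of them a cube of the same size, disjoint from the collar. Let $Z$ be the union of the collar and the cube, and let $N\subset M$ and $N'\subset M'$ be the closures of its complement. By the uniqueness of PL collars and the PL disk theorem, we may assume that the given PL homeomorphism is the identity on $Z$, after reflecting one of the cubes if necessary. Then $(N,N')$ is a balanced move.

Rescaling both manifolds by the same integer, we may assume that $Z\cup N\cup N'$ has a unimodular triangulation with $Z,N,N'$ as subcomplexes. Fix two disjoint closed cubes $R$ and $S$ in the interior of the cube of $Z$. We will use $R$ as the working space in Proposition~\ref{prop-balanced} and $S$ for storage. Fix an integer $w\ge2$ so large that $R$ is big enough for the move $(\frac1wN,\frac1wN')$.

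\medskip
\emph{Step 2: shrinking one vertex at a time.}
Order the vertices, so that each $n$-simplex is identified with $\{1\ge x_1\ge\dots\ge x_n\ge0\}$. Subdivide it by the hyperplanes $x_i\in\frac1k\ZZ$ and $x_i-x_j\in\frac1k\ZZ$. We obtain a triangulation into simplices that are $\frac1k$ times a unimodular one. It has at most $Ck^n$ vertices, and each vertex lies in at most $C$ simplices, with $C$ independent of $k$. We take $k$ large and will specify it at the end.

Given a function $\omega$ from the vertices of $M$ to $\{1,w\}$, define a ZPL manifold $M[\omega]$ by replacing the simplex with vertices $v_0,\dots,v_d$ by
$$\Big\{x\in\RR_{\ge0}^{d+1}\ \Big|\ \sum_i\omega(v_i)x_i=\tfrac1k\Big\},$$
with the lattice induced from $\ZZ^{d+1}$. For $\omega\equiv1$ we get $M$. Let $\omega_\infty$ be $w$ on the vertices of $N$ and $1$ on all others, and use the same notation for $M'$. Then
\begin{equation}\label{eq-shrunk}
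M[\omega_\infty]=\tilde Z\cup\tfrac1wN,\qquad M'[\omega_\infty]=\tilde Z\cup\tfrac1wN'
\end{equation}
with the same $\tilde Z$.

We pass from $\omega\equiv1$ to $\omega_\infty$ by changing one value at a time from $1$ to $w$. Each change is a move on the closed star of the vertex, since the link is unaffected. For large $k$, these stars avoid $R$, $S$ and $\partial M$. After dilation by $k$, all moves that occur for $M$ or $M'$ belong to a finite list $\mu_1,\dots,\mu_s$ that is independent of $k$.

Let $-P_a\in V$ be the increment of $\mu_a$. The volume of the $n$-simplex with weights $\omega_0,\dots,\omega_n$ is
$$\frac{\gcd(\omega_0,\dots,\omega_n)}{n!\,k^n\,\omega_0\cdots\omega_n},$$
which does not increase when one weight is multiplied by $w$. Hence the $k^n$-coefficient of each $P_a$ is non-negative.

\medskip
\emph{Step 3: storing what is removed.}
Choose a rational $\theta>0$, independent of $k$, such that $S$ contains $2Ck^n$ disjoint cubes of side $\theta/k$ for all large $k$. We call these cubes \emph{slots}. By Lemma~\ref{lem-realize}, there are moves $(Q_\theta,D_a)$ with increment $P_a$.

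Whenever we perform $\frac1k\mu_a$ in Step~2, we also replace an unused slot by $\frac1kD_a$. The combined move is balanced, and it is $\frac1k$ times one of $s$ fixed moves. For large $k$, the cube $R$ is big enough for all of them. By Proposition~\ref{prop-balanced}, $M$ is isomorphic to $M[\omega_\infty]$ with $\frac1kD_a$ stored in $\alpha_a$ slots, for some $\alpha\in\NN^s$. In the same way, $M'$ is isomorphic to $M'[\omega_\infty]$ with $\frac1kD_a$ stored in $\beta_a$ slots. We can use disjoint sets of slots for $\alpha$ and $\beta$.

\medskip
\emph{Step 4: comparison.}
By \eqref{eq-shrunk} and the choice of $w$, Proposition~\ref{prop-balanced} allows us to replace $\frac1wN$ by $\frac1wN'$. So $M$ is isomorphic to $M'[\omega_\infty]$ with the storage $\alpha$. From $E_M=E_{M'}$ we conclude
\begin{equation}\label{eq-relation}
\sum_a\alpha_aP_a=\sum_a\beta_aP_a.
\end{equation}
By Gordan's lemma, the monoid of all pairs $(\alpha,\beta)\in\NN^{2s}$ satisfying \eqref{eq-relation} is finitely generated, and it does not depend on $k$. A generator $(\alpha',\beta')$ defines a balanced move: replace $\alpha'_a$ copies of $D_a$ by cubes $Q_\theta$, and replace $\beta'_a$ further cubes by $D_a$, for all $a$. For large $k$, the cube $R$ is big enough for $\frac1k$ times each of these finitely many moves.

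Fix $k$ satisfying all the requirements, and write $(\alpha,\beta)$ as a sum of generators. Applying the corresponding moves turns the storage $\alpha$ into the storage $\beta$ without changing the isomorphism class. Thus $M\cong M'$.
\end{proof}

\begin{corollary}\label{cor-balls}
Two ZPL $n$-balls $B,B'$ with $E_B=E_{B'}$ are isomorphic.
\end{corollary}
\begin{proof}
Macdonald's reciprocity \cite{Mac} gives $E_{\partial B}(k)=E_B(k)-(-1)^nE_B(-k)$, so the boundary spheres have the same Ehrhart polynomial. They are isomorphic by Theorem~\ref{thm-zpl} if $n\ge3$, and because they are circles of equal length if $n=2$. The isomorphism extends to a PL homeomorphism of the balls, and Theorem~\ref{thm-zpl} applies again.
\end{proof}

\section{Broken Toric Varieties}\label{sec-broken}
Let $\shP$ be a decomposition of a connected ZPL space $B$ into lattice polytopes, any two of which meet in a common face or not at all.

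\begin{definition}\label{def-broken}
A \emph{broken toric variety} with intersection complex $(B,\shP)$ is a polarized scheme $(X_0,L_0)$ with closed subvarieties $X_\sigma$ for $\sigma\in\shP$ such that
\begin{enumerate}
\item $(X_\sigma,L_0|_{X_\sigma})$ is isomorphic to the polarized toric variety of $\sigma$, with $X_\tau$ corresponding to the orbit closure of $\tau$ for each face $\tau\subset\sigma$,
\item $X_\sigma\cap X_{\sigma'}=X_{\sigma\cap\sigma'}$ and $\shO_{X_0}=\varprojlim_\sigma\shO_{X_\sigma}$.
\end{enumerate}
\end{definition}

Gluing the toric varieties by the standard inclusions of orbit closures gives an example $X(B,\shP)$. Its underlying scheme depends only on the normal fans of the cells and on the face relations. In general, the gluing may be twisted by torus translations as in \cite{GS06}.

\begin{lemma}\label{lem-basis}
The ring $\bigoplus_kH^0(X_0,L_0^k)$ has a basis $\{\vartheta_p\}$ indexed by the lattice points of the cone over $B$. The product $\vartheta_p\vartheta_q$ is a non-zero multiple of $\vartheta_{p+q}$ if $p,q$ lie in the cone over a common cell, and it is zero otherwise. In particular, the Hilbert polynomial of $(X_0,L_0)$ is $E_B$.
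\end{lemma}
\begin{proof}
A monomial section on $X_\sigma$ is determined up to a scalar by its vanishing orders along the toric divisors. So its restriction to $X_\tau$ is either zero or a non-zero multiple of the corresponding monomial. Let $p$ be interior to the cone over $\tau$, and choose a monomial for $p$ on $X_\tau$. It extends uniquely to a multiple of the monomial for $p$ on each $X_\sigma\supset X_\tau$. We extend it by zero to the other strata and call the result $\vartheta_p$. These sections form a basis by (2). The product formula can be checked on the smallest stratum on which both factors are non-zero.
\end{proof}

The following is the usual Mumford degeneration. Note that the twisting disappears in the limit.

\begin{proposition}\label{prop-mumford}
Let $K$ be a unimodular triangulation of $kB$ that is regular over $k\shP$. There is a polarized flat family over $\mathbb A^1$ whose fiber over $0$ is $(\PP(K),\shO(1))$ and whose other fibers are isomorphic to $(X_0,L_0^k)$.
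\end{proposition}
\begin{proof}
Choose a function $\phi\ge0$ that exhibits the regularity and is integer valued on the vertices of $K$. Extend it homogeneously to the cone. Filter $A=\bigoplus_mH^0(X_0,L_0^{km})$ by the spans of the $\vartheta_p$ with $\phi(p)\le j$. For $p,q$ in the cone over a common cell we have $\phi(p+q)\le\phi(p)+\phi(q)$, with equality if and only if they lie in the cone over a common simplex of $K$.

So in $\gr A$, the product $\vartheta_p\vartheta_q$ is a non-zero multiple of $\vartheta_{p+q}$ in the latter case and zero otherwise. By unimodularity, $\gr A$ is generated by the $\vartheta_v$ for the vertices $v$ of $K$. The monomials in these generators that are supported on simplices form a basis, and all others vanish. Thus $\gr A$ is the Stanley--Reisner ring of $K$, and the Rees algebra gives the family.
\end{proof}

\begin{corollary}\label{cor-common}
Let $(X_0,L_0)$ and $(X_0',L_0')$ be broken toric varieties whose intersection complexes are isomorphic as ZPL spaces. Then, for suitable $k$ and $K$, both $(X_0,L_0^k)$ and $(X_0',L_0'^k)$ degenerate to $(\PP(K),\shO(1))$ as in Proposition~\ref{prop-mumford}.
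\end{corollary}
\begin{proof}
We view $\shP$ and $\shP'$ as rational decompositions of the same space, and we need a common regular refinement.

Every rational subdivision $\shQ$ of $\shP$ has a refinement that is regular over $\shP$. Indeed, by transitivity and Theorem~\ref{thm-kkms} we may assume that $\shP$ is a triangulation, which we embed in a standard simplex. Let $\ell_i$ be finitely many rational affine functions whose equations and inequalities cut out the cells of $\shQ$. The convex function $\sum|\ell_i|$ induces the desired refinement.

Choose $\shQ_1$ regular over $\shP$ and refining $\shP'$. Then choose $\shQ_2$ regular over $\shP'$ and refining $\shQ_1$. Restricting the convex function shows that $\shQ_2$ is regular over $\shQ_1$, and hence also over $\shP$. Now apply Theorem~\ref{thm-kkms} to $\shQ_2$.
\end{proof}

\begin{lemma}\label{lem-slc}
If $B$ is a PL sphere, then $X_0$ is slc and $\omega_{X_0}\cong\shO_{X_0}$.
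\end{lemma}
\begin{proof}
The Stanley--Reisner ring of a sphere is Gorenstein with $a$-invariant zero \cite[\S5.6]{BH}. In the proof of Proposition~\ref{prop-mumford}, both properties pass from $\gr A$ to $A$. So $X_0$ is Gorenstein with trivial dualizing sheaf. It has normal crossings in codimension one. Its normalization is a disjoint union of toric varieties with the toric boundary as conductor, and these pairs are log canonical.
\end{proof}

\section{Connecting Calabi--Yau Manifolds}\label{sec-connect}
\subsection{Equal Hilbert Polynomials}
\begin{proof}[Proof of Theorem~\ref{thm-polarized}]
Let $X_0,X_0'$ be the broken toric limits and $B,B'$ their intersection complexes. By flatness and Lemma~\ref{lem-basis}, $E_B=E_{B'}$. Hence $B\cong B'$ by Theorem~\ref{thm-zpl} or Corollary~\ref{cor-balls}. Take $k$ and $K$ from Corollary~\ref{cor-common}.

Choose $r$ so large that $L^{kr}$, $L_0^{kr}$ and $\shO(r)$ are very ample without higher cohomology on $X$, $X_0$ and $\PP(K)$, and likewise for $X'$ and $X_0'$. Consider the family containing $X$ and $X_0$, restricted to the open set of the base where these conditions hold. The frame bundle of the direct image of the $kr$th power of the polarization is irreducible. So one irreducible component $\mathcal H$ of the Hilbert scheme contains the $\mathrm{PGL}$-orbits of both $X$ and $X_0$. By Proposition~\ref{prop-mumford}, the Hilbert point of $(\PP(K),\shO(r))$ lies in the closure of the orbit of $X_0$, and therefore in $\mathcal H$. The universal family over $\mathcal H$ exhibits $(\PP(K),\shO(r))$ as a limit of $(X,L^{kr})$. The same argument applies to $X'$.
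\end{proof}

\subsection{Schoen's Threefold}
\begin{lemma}\label{lem-simply-connected}
If a simply connected projective manifold $X$ has a broken toric limit $X_0$, then the intersection complex $B$ is simply connected.
\end{lemma}
\begin{proof}
Restricting to a curve, we obtain a smoothing $\shX$ of $X_0$ over a small disk. Its other fibers are diffeomorphic to $X$, and it retracts to $X_0$. Since $X_0$ is reduced, $\shX$ is normal, so $\pi_1(\shX\setminus X_0)\to\pi_1(\shX)$ is surjective. The first group is generated by the boundary of a local section through a smooth point of $X_0$, and this loop is contractible in $\shX$. Thus $X_0$ is simply connected. A connected covering of $B$ gives a connected covering of $X_0$ of the same degree, by gluing copies of the $X_\sigma$. So it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $L$ be the polarization of the toric degeneration of $X$. By Lemma~\ref{lem-simply-connected} and the Poincar\'e conjecture \cite{MT}, its intersection complex is a PL $3$-sphere. Riemann--Roch gives
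$$\chi(X,L^k)=\frac{L^3}{6}k^3+\frac{c_2\cdot L}{12}k.$$
We have $c_2\cdot L>0$. Indeed, this number is a positive multiple of the squared $L^2$-norm of the curvature of the Ricci-flat metric \cite{Yau}, see \cite[IV.4]{Kob}, and a compact flat manifold is not simply connected.

Let $S\subset\PP^1\times\PP^2\times\PP^2$ be Schoen's threefold, with hyperplane classes $H_0,H_1,H_2$ and coordinates $u_i,x_i,y_i$ on the three factors. Polarize it by $L_S=aH_0+bH_1+cH_2$ with positive integers $a,b,c$. It has the limit
$$u_0x_0x_1x_2=u_1y_0y_1y_2=0.$$
This is a reduced complete intersection and a union of toric strata, so it is broken toric. With $\Delta$ the standard triangle, its intersection complex is
$$\big(\{0\}\times b\Delta\times c\,\partial\Delta\big)\ \cup\ \big([0,a]\times b\,\partial\Delta\times c\,\partial\Delta\big)\ \cup\ \big(\{a\}\times b\,\partial\Delta\times c\Delta\big).$$
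This is the genus one Heegaard splitting of $S^3$.

On $S$ we have $H_0H_1H_2=9$ and $H_1^2H_2=H_1H_2^2=3$, and all other triple products vanish. Adjunction gives $c_2(S)=3(H_1^2+H_2^2+H_0H_1+H_0H_2)$. Hence
\begin{equation}\label{eq-schoen}
L_S^3=54abc+9bc(b+c),\qquad c_2(S)\cdot L_S=36(b+c).
\end{equation}
Choose positive rational numbers $b,c$ with $36(b+c)=c_2(X)\cdot L$, and with $c$ so small that $9bc(b+c)<L^3$. The equation $L_S^3=L^3$ is linear in $a$ and has a positive rational solution. Multiplying $L$ and $(a,b,c)$ by a common denominator, we obtain polarizations of $X$ and $S$ with the same Hilbert polynomial. Now apply Theorem~\ref{thm-polarized}.
\end{proof}

\subsection{Changing the Polarization}
\begin{proof}[Proof of Theorem~\ref{thm-unpolarized}]
Let $X_0,X_0'$ be the broken toric limits and $B,B'$ their intersection complexes. Join $X$ to $X_0$ by an irreducible curve in the base of the degeneration, and discard the other points with singular fibers. The smooth fibers are deformations of $X$, so they are Calabi--Yau. Do the same for $X'$. By Corollary~\ref{cor-common} and Lemma~\ref{lem-slc}, broken toric varieties with isomorphic spherical intersection complexes are joined by a chain of the required kind. It remains to change the Ehrhart polynomial.

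Set $r=\dim V$ and choose distinct small $\rho_0,\dots,\rho_r$ such that $B$ and $B'$ both contain disjoint copies of $Q_{\rho_0},\dots,Q_{\rho_r}$. By Lemma~\ref{lem-realize}, for small $\eps>0$ there is a move on $Q_{\rho_0}$ with increment $-\eps\sum_{i\ge1}F_{\rho_i}$. Given $\ell\in\QQ_{>0}^r$, let $B(\ell)$ be obtained from $B$ by performing this move and inserting a cylinder of length $\ell_i$ around $Q_{\rho_i}$ for each $i\ge1$, as in Example~\ref{ex-cylinder}. Define $B'(\ell)$ likewise. These are PL spheres, and
$$E_{B(\ell)}=E_B+\sum_{i=1}^r(\ell_i-\eps)F_{\rho_i}.$$

Decompose $B(\ell)$ so that the cells in the cylinders are products $\tau\times[0,\ell_i]$ and all other cells are independent of $\ell$. The normal fans then do not depend on $\ell$. Hence, after clearing denominators, all $B(\ell)$ are intersection complexes of one and the same scheme $X_1$, with different polarizations. Similarly the $B'(\ell)$ belong to a single scheme $X_1'$.

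Theorem~\ref{thm-zpl} gives $B\cong B(\eps,\dots,\eps)$, so $X_0$ is joined to $X_1$. In the same way, $X_0'$ is joined to $X_1'$. Finally, $E_B-E_{B'}\in V$ by Lemma~\ref{lem-bistellar}(5), and the $F_{\rho_i}$ form a basis of $V$. We can therefore choose positive $\ell,\ell'$ with $E_{B(\ell)}=E_{B'(\ell')}$. Then $B(\ell)\cong B'(\ell')$ by Theorem~\ref{thm-zpl}, which joins $X_1$ to $X_1'$.
\end{proof}

\end{document}
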